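\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\def\RR{\mathbb{R}} \def\CC{\mathbb{C}} \def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}} \def\EE{\mathbb{E}}
\def\A{\mathcal{A}} \def\B{\mathcal{B}} \def\D{\mathcal{D}}
\def\Hs{\mathcal{H}} \def\Pol{\mathcal{P}}
\def\Pt{\widetilde{P}} \def\Pw{P_{\mathrm{w}}} \def\Ps{P_{\mathrm{s}}}
\def\Om{\Omega} \def\Ga{\Gamma} \def\ga{\gamma} \def\la{\lambda}
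\def\si{\sigma} \def\ka{\kappa} \def\vphi{\varphi} \def\ep{\varepsilon}
\def\pa{\partial} \def\ii{\mathrm{i}} \def\wh{\widehat}
\def\<{\langle} \def\>{\rangle}

\begin{document}
\title{Smooth approximation in maximal domains and Dirichlet sets for constant coefficient operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For scalar differential operators $P(D)$ with constant coefficients, we determine when smooth functions are dense in the domain of the maximal operator in $L^2(\Om)$ for every open set $\Om\subseteq\RR^n$. Hörmander proved in 1955 that this is so if $P$ is of local type, i.e., hypoelliptic in the variables on which it depends. We prove that his condition is also necessary. For every other operator, including the wave and Schrödinger operators in all dimensions, there is a bounded domain on which the closure of the smooth functions has infinite codimension. To this end we construct Cantor sets that are not removable for $L^2$-solutions and on which certain exponential solutions of growing frequency converge to a nonzero limit. The construction combines resolution of singularities with a random interpolation procedure.
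\end{abstract}

\noindent
MSC-classes: 35E20, 46E35, 47F05, 35B60, 35H10, 43A46

\tableofcontents

\section{Introduction}\label{s:Int}

A linear partial differential equation with constant complex coefficients in an open set $\Om\subseteq\RR^n$ has the form
\[
P(D)u=f,\qquad D=-\ii\pa ,
\]
where $P$ is a polynomial of degree $m\ge1$. There are two classical ways to associate with it a maximal operator in $L^2(\Om)$. The \emph{weak} maximal operator $\Pw$ acts in the sense of distributions on
\[
\dom\Pw=\{u\in L^2(\Om)\ :\ P(D)u\in L^2(\Om)\}.
\]
The \emph{strong} maximal operator $\Ps$ is the closure of the restriction of $\Pw$ to $C^\infty(\Om)\cap\dom\Pw$. No smoothness up to the boundary is required here. So the equality $\Ps=\Pw$ is the counterpart for the graph norm of the theorem `$H=W$' of Meyers and Serrin \cite{MS64}, which holds for Sobolev spaces on all open sets.

The aim of this paper is to find all polynomials $P$ such that $\Ps=\Pw$ for every $\Om$. We put no restrictions on the dimension, the order, the lower order terms, or the multiplicity of the characteristics.

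For first order operators, the identity of weak and strong extensions goes back to Friedrichs \cite{F44}. For higher orders the difficulty is that multiplication by a cutoff function need not preserve $\dom\Pw$. Hörmander \cite{H55} singled out the operators for which it does, called them operators \emph{of local type}, and characterized them algebraically. They are the operators that are hypoelliptic in the variables on which they actually depend. For these operators he proved that $\Ps=\Pw$ on every open set. He returned to the comparison of the definitions of maximal operators in \cite{H58}, where he showed that they do not always agree; see also \cite{H61} for variable coefficients.

More recently, Guidetti, Güneysu, and Pallara \cite{GGP17} asked under which assumptions on a family of differential operators the smooth sections are dense in the associated graph space. They proved density when the graph space is contained in the local Sobolev space of order $m-1$, and they gave a counterexample with a degenerate ordinary differential operator of third order.

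All these positive results rest on partitions of unity. They leave open whether the density can hold on all open sets for some other reason, and in particular whether Hörmander's theorem has a converse. The simplest way to get a counterexample is to delete a point from a ball (see Example \ref{ex:plane}). However, this is possible only if a point can carry a singularity of an $L^2$-solution. That excludes the wave operator in two or more space dimensions and the Schrödinger operator in all dimensions. To our knowledge, no necessary and sufficient condition has been available.

We show that the converse holds in full generality. The classical results used in the proof are stated in Sections \ref{s:B} and \ref{s:chart}.

\textbf{Notation and terminology.}
Domains of closed operators carry the graph norms. Inner products $(\cdot|\star)$ are linear in the first argument, and $\<\mu,\vphi\>$ is the bilinear pairing of a distribution with a test function. For a compactly supported distribution $\mu$, we put $\wh\mu(\zeta)=\<\mu,e^{-\ii x\cdot\zeta}\>$, $\zeta\in\CC^n$. We write $P^{(\alpha)}=\pa^\alpha P$ and
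\[
\Pt(\xi)=\Bigl(\sum_\alpha|P^{(\alpha)}(\xi)|^2\Bigr)^{1/2},\qquad
d(\xi)=\dist\bigl(\xi,\{\zeta\in\CC^n:P(\zeta)=0\}\bigr),\qquad \xi\in\RR^n .
\]
By $\Pol_M$ we denote the space of complex polynomials on $\RR^n$ of degree at most $M$, and by $T_{[j]}$ the homogeneous part of degree $j$ of a polynomial $T$. The closed ball of radius $r$ about $0$ is $B_r$. The letters $c$ and $C$ stand for positive constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$.

\section{Main results and methods of the paper}

\subsection{Main results on weak and strong maximal operators}\label{s:Main}

\begin{defn}[cf. \cite{H55}]\label{d:complete}
Let $\Lambda(P)=\{e\in\RR^n:\pa_eP=0\}$. The polynomial $P$ is called \emph{complete} if $\Lambda(P)=\{0\}$. In general, after an orthogonal change of variables one has $P(\xi',\xi'')=P_\circ(\xi')$ with a complete polynomial $P_\circ$ on $\RR^{n'}$, $n'=n-\dim\Lambda(P)$. We call $P_\circ$ the \emph{reduced polynomial}.
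\end{defn}

\begin{defn}[cf. \cite{H55}]
The polynomial $P$ is \emph{hypoelliptic} if, in every open set, all distribution solutions of $P(D)u=0$ are smooth. It is \emph{of local type} if $\vphi u\in\dom\Pw$ for every open $\Om$, every $u\in\dom\Pw$, and every $\vphi\in C_0^\infty(\Om)$.
\end{defn}

\begin{thm}\label{t:main}
For a nonconstant polynomial $P$, the following statements are equivalent:
\begin{itemize}
\item[(i)] $\Ps=\Pw$ for every open set $\Om\subseteq\RR^n$.
\item[(ii)] $\Ps=\Pw$ for every bounded connected open set $\Om\subset\RR^n$.
\item[(iii)] The reduced polynomial $P_\circ$ is hypoelliptic.
\item[(iv)] $P$ is of local type.
\end{itemize}
\end{thm}

This theorem is proved in Section \ref{s:App}. The implications (iii) $\Leftrightarrow$ (iv) $\Rightarrow$ (i) are due to Hörmander \cite{H55}. The new implication is (ii) $\Rightarrow$ (iii), which is obtained from the next result.

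\begin{thm}\label{t:K}
Let $P$ be complete and not hypoelliptic, and let $G\subset\RR^n$ be a nonempty bounded open set. Then there exists a totally disconnected compact set $K\subset G$ of Lebesgue measure zero with the following property. For $\Om=G\setminus K$, the kernel of $\Pw$ contains an infinite sequence that is linearly independent modulo $\dom\Ps$.
\end{thm}

Theorem \ref{t:K} follows from the more precise Theorem \ref{t:Green}. The latter also shows that nothing changes if $C^\infty(\Om)$ is replaced by $H^{m-1}_{\mathrm{loc}}(\Om)$ in the definition of $\Ps$.

\begin{ex}\label{ex:plane}
Let $P(D)=\pa_1\pa_2$ and $\Om=(-1,1)^2\setminus\{0\}$. The indicator function of the first quadrant belongs to $\ker\Pw$. It is a fundamental solution, and Case 1 of the proof of Theorem \ref{t:Green} shows that it does not belong to $\dom\Ps$. This elementary mechanism, for which we claim no novelty (cf. \cite{H58}), works for non-hypoelliptic $P$ exactly when $\int_{\RR^n}\Pt^{-2}<\infty$.
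\end{ex}

\begin{ex}\label{ex:wave}
The wave polynomial $\tau^2-|\xi|^2$ and the Schrödinger polynomial $\tau+|\xi|^2$ on $\RR\times\RR^k$ are complete and have unbounded sets of real zeros. So Theorem \ref{t:K} applies to both of them for all $k\ge1$. A direct calculation gives $\int\Pt^{-2}=\infty$ for $k\ge2$ in the first case and for $k\ge1$ in the second. In these cases no countable set $K$ can serve, see Remark \ref{r:points}.
\end{ex}

\begin{ex}
A homogeneous polynomial is hypoelliptic only if it is elliptic. Thus, a homogeneous $P$ satisfies (i) if and only if $P_\circ$ is elliptic. In particular, a real quadratic form satisfies (i) if and only if it is semidefinite.
\end{ex}

\subsection{Trace spaces and harmonic analysis tools of the paper}\label{s:Tools}

The proof of Theorem \ref{t:K} splits into three steps.

In the 1st step (Section \ref{s:Trace}), we pass from $\dom\Pw$ to a space of traces on $K$. Let $\B$ be Hörmander's space $B_{2,1/\Pt}$, i.e., the Hilbert space of tempered distributions $\mu$ such that $\wh\mu$ is a function and
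\[
\|\mu\|_\B^2:=\int_{\RR^n}|\wh\mu(\xi)|^2\,\Pt(\xi)^{-2}\,d\xi<\infty .
\]
For a compact set $K$, put $\B_K=\{\mu\in\B:\supp\mu\subseteq K\}$. If $K$ has measure zero, the singular part of $P(D)u$ defines a map of $\dom\Pw$ onto $\B_K$. This is the usual point of view in the theory of removable singularities \cite{L67,HP70}. For smooth $u$, the Fourier transform of the trace tends to zero along the zeros of $P$ that go to infinity with bounded imaginary parts. So we need a set $K$ for which this decay survives the passage to the closure in $\B_K$.

\begin{defn}\label{d:Dir}
Let $\xi_j\in\RR^n$ and $|\xi_j|\to\infty$. We call a compact set $K$ a \emph{$\B$-Dirichlet set along $(\xi_j)$} if
\[
\sup\{|\wh\mu(\xi_j)-\wh\mu(0)|\ :\ \mu\in\B_K,\ \|\mu\|_\B\le1\}\to0\quad\text{as }j\to\infty .
\]
\end{defn}

With the space of finite measures in place of $\B$, this is the classical notion of a Dirichlet set, on which $e^{\ii\xi_j\cdot x}\to1$ uniformly \cite{LP71}. The difficulty in our setting is that the elements of $\B_K$ need not be measures. They can feel the derivatives of $e^{\ii\xi_j\cdot x}$, which are large. The set $K$ has to be thin enough to suppress this effect and thick enough to have $\B_K\ne\{0\}$.

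\begin{thm}\label{t:Dir}
Let $P$ be complete and $\int_{\RR^n}\Pt^{-2}=\infty$. Then there exists a subspace $U\ne\{0\}$ of $\RR^n$ with the following properties:
\begin{itemize}
\item[(i)] If $P$ is not hypoelliptic, there are $\xi_j\in U$ such that $|\xi_j|\to\infty$ and $\sup_jd(\xi_j)<\infty$.
\item[(ii)] Let $\xi_j\in U$ be arbitrary with $|\xi_j|\to\infty$. Then every nonempty open set $G$ contains a totally disconnected compact set $K$ of measure zero that is a $\B$-Dirichlet set along a subsequence of $(\xi_j)$, and such that $\B_K$ contains a nonnegative measure with infinite support.
\end{itemize}
\end{thm}

In the 2nd step (Section \ref{s:Weight}), we define $U$ and prove statement (i). We use resolution of singularities, in the way familiar from the study of integrals of powers of analytic functions \cite{A70}, to find a region that carries the fastest growing part of the integral of $\Pt^{-2}$. The subspace $U$ consists of the directions in which this region is unbounded.

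In the 3rd step (Section \ref{s:Random}), we prove statement (ii). A smooth density is replaced repeatedly by a cloud of small random balls placed near the hyperplanes $\xi_j\cdot x\in2\pi\ZZ$. The number of balls is slightly above the critical one at which the cloud ceases to be negligible for $\B$. Such critical clouds are well known from homogenization \cite{RT75,CM82}. To control all distributions supported in the cloud, we discard a small fraction of the balls. This selection is in the spirit of restricted invertibility \cite{BT87}, but we only need an elementary version, which is proved in Lemma \ref{l:select}.

\section{Trace spaces on compact null sets}\label{s:Trace}

\subsection{The space $\B$ and translation invariant algebras}\label{s:B}

Taylor's formula gives
\begin{equation}\label{e:temp}
c\le\Pt(\xi+\eta)\le C(1+|\eta|)^m\Pt(\xi),\qquad\xi,\eta\in\RR^n .
\end{equation}
Hence $L^2(\RR^n)\subseteq\B\subseteq H^{-m}(\RR^n)$ with continuous embeddings, and
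\begin{equation}\label{e:mult}
\|\vphi\mu\|_\B\le C\|\mu\|_\B\int(1+|\eta|)^m|\wh\vphi(\eta)|\,d\eta,\qquad\vphi\in C_0^\infty(\RR^n),\ \mu\in\B .
\end{equation}
All the operators $P^{(\alpha)}(D)$ are bounded from $L^2(\RR^n)$ to $\B$. We use two classical results, see \cite[Theorems 10.1.24, 10.2.1, and 11.1.3]{H83}:
\begin{itemize}
\item[(H1)] $P(D)$ has a fundamental solution $E$ such that $E*\mu\in L^2_{\mathrm{loc}}(\RR^n)$ for all compactly supported $\mu\in\B$.
\item[(H2)] $P$ is hypoelliptic if and only if $d(\xi)\to\infty$ as $|\xi|\to\infty$.
\end{itemize}

\begin{rem}\label{r:points}
The space $\B_{\{x\}}$ is finite-dimensional because it is contained in $H^{-m}$. A nonzero element of it can be multiplied by a test function so as to give the Dirac measure $\delta_x$. Thus,
\[
\B_{\{x\}}\ne\{0\}\quad\Longleftrightarrow\quad\delta_x\in\B\quad\Longleftrightarrow\quad\int\Pt^{-2}<\infty .
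\]
If the integral diverges, then by (\ref{e:mult}) the support of an element of $\B$ has no isolated points. In this case $\B_K=\{0\}$ for all countable compact sets $K$.
\end{rem}

\begin{lem}\label{l:alg}
Let $\A$ be an algebra of complex polynomials on $\RR^n$ that contains the constants and is closed under complex conjugation and differentiation. Then there is a subspace $U\subseteq\RR^n$ such that $\A=\{T:\pa_eT=0\text{ for all }e\in U\}$.
\end{lem}
\begin{proof}
The space of linear forms in $\A$ has a real basis. Choose linear coordinates $\xi=(\xi',\xi'')$ such that this basis consists of the components of $\xi''$. Then $\CC[\xi'']\subseteq\A$. Suppose that the inclusion is strict, and take $T\in\A\setminus\CC[\xi'']$ of the least degree. All first derivatives of $T$ belong to $\CC[\xi'']$. So every second derivative of $T$ that involves a component of $\xi'$ vanishes, and $T=a\cdot\xi'+T_0(\xi'')$ with a constant vector $a$. Then $a\cdot\xi'\in\A$, which gives $a=0$, a contradiction. The lemma follows with $U=\{\xi''=0\}$.
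\end{proof}

\begin{cor}[cf. \cite{H55}]\label{c:growth}
If $P$ is complete, there exists $\la\in(0,1]$ such that
\begin{equation}\label{e:growth}
\Pt(\xi)\ge c(1+|\xi|)^\la,\qquad\xi\in\RR^n .
\end{equation}
\end{cor}
\begin{proof}
Apply Lemma \ref{l:alg} to the algebra generated by all $P^{(\alpha)}$ and their conjugates. Here $U\subseteq\Lambda(P)=\{0\}$. So every coordinate function is a polynomial in these generators and is bounded by a constant times a power of $\Pt$.
\end{proof}

\subsection{The trace map and traces of smooth functions}

Let $G\subset\RR^n$ be bounded and open, let $K\subset G$ be a compact set of measure zero, and let $\Om=G\setminus K$. We identify $L^2(\Om)$ with $L^2(G)$. For $u\in\dom\Pw$, define the \emph{trace} $\Ga u$ as the distribution $P(D)u-\Pw u$ in $G$, where the first term is computed in $G$. In other words,
\begin{equation}\label{e:Green}
\<\Ga u,v\>=\int_\Om u\,P(-D)v\,dx-\int_\Om(\Pw u)\,v\,dx,\qquad v\in C_0^\infty(G).
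\end{equation}
The support of $\Ga u$ lies in $K$, so $\Ga u$ can be regarded as a distribution on $\RR^n$.

\begin{prop}\label{p:trace}
The map $\Ga$ is bounded from $\dom\Pw$ to $\B_K$, and $\Ga(\ker\Pw)=\B_K$.
\end{prop}
\begin{proof}
Let $\chi\in C_0^\infty(G)$ be equal to $1$ near $K$. The transposed Leibniz formula gives
\[
\Ga u=\chi\Ga u=\sum_\alpha\frac1{\alpha!}P^{(\alpha)}(D)\bigl[u\,(-D)^\alpha\chi\bigr]-\chi\Pw u .
\]
This proves the first statement. If $\mu\in\B_K$, then the restriction $u$ of $E*\mu$ to $G$ belongs to $L^2(G)$ by (H1). Since $P(D)u=\mu$ in $G$, we get $\Pw u=0$ and $\Ga u=\mu$.
\end{proof}

\begin{lem}\label{l:smooth}
Let $u\in H^{m-1}_{\mathrm{loc}}(\Om)\cap\dom\Pw$, and let $\chi\in C_0^\infty(G)$ be locally constant near $K$. Assume that
\begin{equation}\label{e:zeros}
P(\zeta_j)=0,\qquad|\re\zeta_j|\to\infty,\qquad\sup_j|\im\zeta_j|<\infty .
\end{equation}
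Then $\wh{\chi\Ga u}(\zeta_j)\to0$.
\end{lem}
\begin{proof}
We have $P(D)(\chi u)=\chi\Ga u+g$ with $g=\chi\Pw u+[P(D),\chi]u$. The commutator has order at most $m-1$, and its coefficients belong to $C_0^\infty(\Om)$. So $g$ is a compactly supported $L^2$-function. The Fourier transform of $P(D)(\chi u)$ vanishes at $\zeta_j$, whence $\wh{\chi\Ga u}(\zeta_j)=-\wh g(\zeta_j)$. The functions $e^{x\cdot\im\zeta_j}g$ form a precompact subset of $L^1(\RR^n)$, and the Riemann--Lebesgue lemma holds uniformly on such subsets. Thus, $\wh g(\zeta_j)\to0$.
\end{proof}

\section{Polynomials on the dominant region of the weight}\label{s:Weight}

In this and the next section, $P$ is complete and $\int\Pt^{-2}=\infty$ (so $n\ge2$). We put
\[
\ga:=\inf\Bigl\{s\in\RR\ :\ \int(1+|\xi|)^{-s}\,\Pt(\xi)^{-2}\,d\xi<\infty\Bigr\}.
\]
By (\ref{e:growth}), $0\le\ga\le n-2\la$.

\subsection{A chart at infinity}\label{s:chart}

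We use Hironaka's theorem \cite{Hi64} in the following form, see \cite[Theorem 2.3]{W09} and also \cite{A70}.
\begin{itemize}
\item[(R)] Let $F\not\equiv0$ be a real polynomial with $F(0)=0$. There are a neighborhood $W$ of $0$ in $\RR^n$, a real analytic $n$-dimensional manifold $X$, and a proper analytic map $\phi:X\to W$ that is an analytic isomorphism over $W\setminus F^{-1}(0)$ and has the following property. Every point of $\phi^{-1}(0)$ is the center of a chart in which both $F\circ\phi$ and the Jacobian determinant of $\phi$ are monomials multiplied by nonvanishing analytic functions.
\end{itemize}

\begin{lem}\label{l:chart}
There exist $p\in\NN$, $t_0>0$, a closed cube $Y\subset\RR^{n-1}$, and an injective map $\Xi:[t_0,\infty)\times Y\to\RR^n$ such that $t^{-2p}\,\Xi(t,y)$ is an analytic function of $(1/t,y)$ in a neighborhood of $[0,1/t_0]\times Y$, and
\begin{equation}\label{e:chart}
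|\Xi(t,y)|\asymp t^p,\qquad\Pt(\Xi(t,y))^{-2}\,|\det\Xi'(t,y)|\asymp t^{p\ga-1}.
\end{equation}
\end{lem}
\begin{proof}
Substitute $\xi=z/|z|^2$. The function $F_1(z)=|z|^{4m}\Pt(z/|z|^2)^2$ is a polynomial that is positive for $z\ne0$, and
\[
\Pt(\xi)^{-2}d\xi=|z|^{4m-2n}F_1(z)^{-1}dz .
\]
Apply (R) to $F=|z|^2F_1$, whose only real zero is $0$. The ring of analytic germs is factorial. So, in sufficiently small charts, the factors $|\phi|^2$ and $F_1\circ\phi$ are also monomials multiplied by nonvanishing analytic functions. The exponents of the first monomial are even since $|\phi|^2\ge0$.

Cover the compact set $\phi^{-1}(0)$ by finitely many open coordinate cubes that are centered at the centers of such charts and have closures inside them. As $\phi$ is proper, these cubes cover the preimage of a neighborhood of $0$. In each cube, with coordinates $v_1,\dots,v_n$,
\[
|\xi|\asymp\prod_i|v_i|^{-p_i},\qquad\Pt(\xi)^{-2}d\xi\asymp\prod_i|v_i|^{-b_i-1}\,dv ,
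\]
where $p_i\ge0$ and $b_i$ are integers and not all $p_i$ vanish. If $p_i=0$, then $\phi\ne0$ at generic points of $\{v_i=0\}$. At these points $F\circ\phi$ and the Jacobian do not vanish, so $b_i=-1$. It follows that the integral of $|\xi|^{-s}\Pt^{-2}d\xi$ over the cube is finite exactly when $sp_i>b_i$ for all $i$ with $p_i>0$. Therefore, $\ga$ is the largest of the finitely many ratios $b_i/p_i$ with $p_i>0$.

Take a cube and an index, say $i=1$, for which this maximum is attained, and put $p=p_1$. Let $Y$ be a small closed cube in the variables $y=(v_2,\dots,v_n)$ that does not meet the coordinate hyperplanes. Then $\Xi(t,y)=\phi(1/t,y)/|\phi(1/t,y)|^2$ has the required properties for large $t_0$.
\end{proof}

For large $R$, put $t=R^{1/p}$ and $\D_R=\Xi([t,2t]\times Y)$. By (\ref{e:chart}),
\begin{equation}\label{e:DR}
|\xi|\asymp R\ \text{ on }\D_R,\qquad\int_{\D_R}\Pt^{-2}\,d\xi\asymp R^\ga .
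\end{equation}
Let $\nu_R$ be the image of the normalized Lebesgue measure on $[1,2]\times Y\times B_1$ under the map
\[
(s,y,\eta)\mapsto\Xi(st,y)+\eta .
\]
By (\ref{e:chart}), the image of $ds\,dy$ under $(s,y)\mapsto\Xi(st,y)$ has a density comparable to $R^{-\ga}\Pt^{-2}$ on $\D_R$. Together with (\ref{e:temp}) and (\ref{e:growth}), this shows that the probability measure $\nu_R$ has a density $\rho_R$ and that
\begin{equation}\label{e:rho}
|\xi|\asymp R\ \text{ on }\supp\nu_R,\qquad\rho_R\le CR^{-\ga}\Pt^{-2},\qquad\rho_R\le CR^{-\ga-2\la}.
\end{equation}
We denote the norm of $L^2(\nu_R)$ by $\|\cdot\|_R$.

\subsection{The subspace $U$ and the zeros of $P$}

\begin{prop}\label{p:U}
There exists a subspace $U\ne\{0\}$ of $\RR^n$ such that $\dist(\Xi(t,y),U)$ is bounded and the following holds. For every $M\in\NN$, all sufficiently large $R$, and all $T\in\Pol_M$,
\begin{gather}
|T(0)|+\sup_{\supp\nu_R}|T|\le C_M\|T\|_R,\label{e:sup}\\
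|T_{[j]}(\xi)|\le C_MR^{-1/p}|\xi|^j\,\|T\|_R,\qquad\xi\in U,\quad1\le j\le M.\label{e:gain}
\end{gather}
\end{prop}
\begin{proof}
Fix a norm $|\cdot|$ on $\Pol_M$. By Lemma \ref{l:chart} and Taylor's formula in $1/t$,
\begin{equation}\label{e:exp}
T(\Xi(t,y)+\eta)=\sum_{k=0}^{2pM}t^k\,c_k[T](y,\eta)+O(t^{-1}|T|)
\end{equation}
uniformly on $Y\times B_1$. The coefficients $c_k[T]$ are linear in $T$, analytic in $y$, and polynomial in $\eta$. They satisfy $c_k[\pa_lT]=\pa_{\eta_l}c_k[T]$.

Let $\A$ be the algebra of all polynomials that are bounded on $\Xi([t_0,\infty)\times Y)+B_1$. A polynomial $T$ belongs to $\A$ exactly when $c_k[T]=0$ for all $k\ge1$. So $\A$ is closed under differentiation and conjugation. Let $U$ be the subspace given by Lemma \ref{l:alg}. All linear forms that vanish on $U$ belong to $\A$, so $\dist(\Xi,U)$ is bounded. Since $\Xi$ is unbounded, $U\ne\{0\}$.

If $c_k[T]=0$ for all $k\ge0$, then the same is true for all derivatives of $T$. None of them can then be a nonzero constant, and so $T=0$. Since $\Pol_M$ is finite-dimensional, we get
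\begin{equation}\label{e:ck}
|T|\le C\sum_{k\ge0}\|c_k[T]\|_\infty,\qquad
\sup_{\xi\in U,\,|\xi|=1}|T_{[j]}(\xi)|\le C\sum_{k\ge1}\|c_k[T]\|_\infty\quad(j\ge1).
\end{equation}
The second inequality holds because its left side vanishes on $\A\cap\Pol_M$, which is the null space of its right side.

Now replace $t$ by $st$ in (\ref{e:exp}), where $s\in[1,2]$ and $t=R^{1/p}$. As a function of $(s,y,\eta)$, the sum in (\ref{e:exp}) belongs to the space of all functions $\sum_{k=0}^{2pM}s^kg_k(y,\eta)$ with $g_k\in c_k[\Pol_M]$. This space is finite-dimensional and does not depend on $t$. On it the $L^2$-norm, the supremum norm, and $\sum_k\|g_k\|_\infty$ are equivalent. By the first inequality in (\ref{e:ck}), the remainder in (\ref{e:exp}) can be absorbed for large $t$. Thus,
\[
\|T\|_R\asymp\sup_{\supp\nu_R}|T|\asymp\sum_{k\ge0}R^{k/p}\,\|c_k[T]\|_\infty .
\]
Combining this with (\ref{e:ck}), we obtain (\ref{e:sup}) and (\ref{e:gain}).
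\end{proof}

It will be important that the exponent $1/p$ in (\ref{e:gain}) does not depend on $M$.

\begin{proof}[Proof of Theorem \ref{t:Dir} (i)]
If $U=\RR^n$, the statement follows from (H2). Let $U\ne\RR^n$ and suppose, to the contrary, that $d(\xi)\to\infty$ as $|\xi|\to\infty$ in $U$. The function $R\mapsto\min\{d(\xi):\xi\in U,\ |\xi|=R\}$ is semialgebraic. As it tends to infinity, it is at least $cR^a$ for some $a\in(0,1]$ and all large $R$, see \cite[Appendix A]{H83}. Let $A>0$ be a bound for $\dist(\Xi,U)$. Since $d$ is Lipschitz, $d\ge c_1R^a$ on $\D_R$ for some $c_1>0$ and all large $R$.

Next, note that
\begin{equation}\label{e:slow}
\Pt(\xi+\eta)\le C\Pt(\xi)\qquad\text{if }d(\xi)\ge1\text{ and }|\eta|\le d(\xi).
\end{equation}
Indeed, for $\zeta\in\CC^n$ with $|\zeta|\le2d(\xi)$, the roots of the polynomial $z\mapsto P(\xi+z\zeta)$ have modulus at least $1/2$. Hence $|P(\xi+\zeta)|\le3^m|P(\xi)|$, and Cauchy's inequalities in the complex unit ball about $\xi+\eta$ give (\ref{e:slow}).

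Take a unit vector $e\perp U$. The sets $\D_R+3Ale$ with integers $0\le l\le c_1R^a/(3A)$ are pairwise disjoint and lie in $B_{CR}$. By (\ref{e:DR}) and (\ref{e:slow}), the integral of $\Pt^{-2}$ over each of them is at least $cR^\ga$. So $\int_{B_{CR}}\Pt^{-2}\ge cR^{\ga+a}$. However, by the definition of $\ga$, this integral is $O(R^{\ga+a/2})$. This contradiction completes the proof.
\end{proof}

\section{Random construction of $\B$-Dirichlet sets}\label{s:Random}

\subsection{Interpolation in abstract settings}

Let $\Hs$ be a Hilbert space. For $x\in\RR^n$, let $\Pi_x$ be the orthogonal projection onto a subspace $\Hs_x$ of a fixed finite dimension $q$, and let $a_x\in\Hs_x$. We assume that $\Pi_x$ and $a_x$ depend continuously on $x$.

\begin{lem}\label{l:select}
Let $x_1,\dots,x_N$ be independent random points of $\RR^n$ with a common law $\pi$. Assume that $\|a_x\|\le A$ for $\pi$-almost all $x$ and that
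\begin{equation}\label{e:theta}
\int\|\Pi_xh\|^2\,d\pi(x)\le\frac\theta N\|h\|^2,\qquad h\in\Hs .
\end{equation}
Then there exist closed sets $S_i\subseteq\RR^n$, each depending only on $x_1,\dots,x_{i-1}$, and a random vector $h_*\in\Hs$ such that:
\begin{itemize}
\item[(i)] $\pi(\RR^n\setminus S_i)\le4q\theta$ for all $i$;
\item[(ii)] $\Pi_{x_i}h_*=a_{x_i}$ for all $i$ in the set $I:=\{i:x_i\in S_i\}$;
\item[(iii)] $\EE\|h_*\|^2\le3e^{3\theta}NA^2$.
\end{itemize}
\end{lem}
\begin{proof}
We proceed inductively. Let $Q_i$ be the orthogonal projection onto the sum of the spaces $\Hs_{x_j}$ with $j<i$ and $j\in I$. Put $S_i=\{x:\|Q_i\Pi_x\|\le1/2\}$. The rank of $Q_i$ is at most $qN$. Summing (\ref{e:theta}) over an orthonormal basis of its range and bounding the operator norm by the Hilbert--Schmidt norm, we get $\int\|Q_i\Pi_x\|^2d\pi(x)\le q\theta$. Markov's inequality gives (i).

We define vectors $h_i$ in the range of $Q_{i+1}$, starting from $h_0=0$. If $i\notin I$, put $h_i=h_{i-1}$. If $i\in I$, then $\|(1-Q_i)g\|^2\ge\frac34\|g\|^2$ for $g\in\Hs_{x_i}$. So there is a unique $g\in\Hs_{x_i}$ with
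\[
\Pi_{x_i}(1-Q_i)g=a_{x_i}-\Pi_{x_i}h_{i-1},
\]
and we put $h_i=h_{i-1}+(1-Q_i)g$. Then $\Pi_{x_i}h_i=a_{x_i}$. The increment is orthogonal to all previously selected spaces, so (ii) holds for $h_*=h_N$.

Taking the inner product of the equation for $g$ with $g$, we find
\[
\|(1-Q_i)g\|^2\le\tfrac43\|a_{x_i}-\Pi_{x_i}h_{i-1}\|^2\le3A^2+3\|\Pi_{x_i}h_{i-1}\|^2
\]
almost surely. The increment is orthogonal to $h_{i-1}$, and $x_i$ is independent of $h_{i-1}$. Therefore, (\ref{e:theta}) yields
\[
\EE\|h_i\|^2\le(1+3\theta/N)\,\EE\|h_{i-1}\|^2+3A^2 ,
\]
which implies (iii).
\end{proof}

\subsection{Thinning of a smooth density}

\begin{lem}\label{l:osc}
Let $f\in C_0^\infty(\RR^n)$, and let $b\ge0$ be a bounded measurable $2\pi$-periodic function on $\RR$ with mean value $1$. Then for $|\xi|\ge1$ the function $f_\xi(x)=f(x)b(\xi\cdot x)$ satisfies
\[
\|f_\xi-f\|_\B\le C_f\|b\|_\infty|\xi|^{-\la},\qquad\Bigl|\int(f_\xi-f)\,dx\Bigr|\le C_f|\xi|^{-1},
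\]
where $C_f$ does not depend on $b$ and $\xi$.
\end{lem}
\begin{proof}
The Fourier coefficients $b_l$ of $b$ satisfy $|b_l|\le b_0=1$. For $|\eta|\le|\xi|/2$, this gives
\[
|\wh{f_\xi}(\eta)-\wh f(\eta)|\le\sum_{l\ne0}|\wh f(\eta-l\xi)|\le C_f|\xi|^{-n-1}.
\]
Taking $\eta=0$, we get the second estimate. The region $|\eta|\le|\xi|/2$ contributes $O(|\xi|^{-n-2})$ to $\|f_\xi-f\|_\B^2$. By (\ref{e:growth}) and Plancherel's theorem, its complement contributes at most $C|\xi|^{-2\la}\|f_\xi-f\|_{L^2}^2$.
\end{proof}

\begin{prop}\label{p:step}
Let $0\le f\in C_0^\infty(\RR^n)$, $f\ne0$, and $\ep>0$. For every $\xi\in U$ with sufficiently large $|\xi|$, there exists $0\le g\in C_0^\infty(\RR^n)$ such that $\supp g\subseteq\supp f$, $\|g-f\|_\B\le\ep$, and
\begin{equation}\label{e:step}
|\wh\mu(\xi)-\wh\mu(0)|\le\ep\|\mu\|_\B\qquad\text{for all }\mu\in\B_{\supp g}.
\end{equation}
\end{prop}
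\begin{proof}
The function $f$ is an $L^2$-limit of nonnegative test functions supported in the open set $\{f>0\}$. So it is enough to find $g$ supported in an arbitrarily small neighborhood of $\supp f$. We may also assume that $\int f=1$.

Fix the numbers
\[
M_0=(n+2)m,\quad M_1=2(M_0+2n),\quad\beta=\frac1{2pM_1},\quad\si=\frac{\beta\la}2,\quad\ka=\frac\si{n+3},
\]
and then an integer $M\ge M_1$ with $\ka M\ge M_0+2n$. They depend only on $P$. Note that $\beta\le1/2$, $\si\le\la/4$, and $\si\le1/(2p)$. For $\xi\in U$, put
\[
R=|\xi|^{1/\beta},\qquad r=R^{-1-\ka},\qquad N=\lceil R^{\ga+\si}\rceil .
\]
Throughout the proof $R$ is large, and the constants may depend on $P$ and $f$, but not on $\xi$. Since $\ga+\si<n$, we have $N\le R^n$.

\emph{Step 1. The law of the centers.}
Let $b$ be the multiple with mean value $1$ of the indicator function of $\{s\in\RR:\dist(s,2\pi\ZZ)\le R^{-\si}\}$. Put $f_1=f_\xi/\int f_\xi$. By Lemma \ref{l:osc} and the equality $\beta\la=2\si$,
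\begin{equation}\label{e:f1}
\|f_1\|_\infty\le CR^\si,\qquad\|f_1-f\|_\B\le CR^{-\si}.
\end{equation}
Let $x_1,\dots,x_N$ be independent random points with the density $f_1$. Note that $|e^{-\ii x\cdot\xi}-1|\le R^{-\si}$ whenever $f_1(x)\ne0$.

\emph{Step 2. Interpolation.}
Let $\Hs=L^2(\nu_R)$, $e_x(\eta)=e^{-\ii x\cdot\eta}$, and $\Hs_x=\{e_xT:T\in\Pol_M\}$. Define $a_x\in\Hs_x$ by
\begin{equation}\label{e:ax}
(e_xT\,|\,a_x)=e^{-\ii x\cdot\xi}\sum_{j=0}^{M_1}T_{[j]}(\xi)-T(0),\qquad T\in\Pol_M .
\end{equation}
If $f_1(x)\ne0$, then (\ref{e:sup}) and (\ref{e:gain}) give
\[
\|a_x\|_R\le C\bigl(R^{-\si}+R^{-1/p+\beta M_1}\bigr)\le CR^{-\si}.
\]
Let $V_1,\dots,V_q$ be an orthonormal basis of $\Pol_M$ in $\Hs$. By (\ref{e:sup}), $|V_l|\le C$ on $\supp\nu_R$. Plancherel's theorem in the variable $x$, (\ref{e:rho}), and (\ref{e:f1}) yield
\[
\int\|\Pi_xh\|_R^2\,f_1(x)\,dx\le(2\pi)^n\|f_1\|_\infty\sum_{l=1}^q\int|hV_l\rho_R|^2\,d\eta\le CR^{\si-\ga-2\la}\|h\|_R^2 .
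\]
So (\ref{e:theta}) holds with $\theta=CR^{2\si-2\la}\le1$. Lemma \ref{l:select} provides $S_i$, $I$, and $h_*$ such that
\begin{equation}\label{e:h}
\int_{\RR^n\setminus S_i}f_1\,dx\le CR^{2\si-2\la},\qquad\EE\|h_*\|_R^2\le CR^{\ga-\si}.
\end{equation}

\emph{Step 3. The new density.}
Take $0\le\vphi\in C_0^\infty(\RR^n)$ with $\supp\vphi\subseteq B_1$ and $\int\vphi=1$. Put $\vphi_r=r^{-n}\vphi(\cdot/r)$ and
\[
g=\frac1N\sum_{i=1}^NX_i,\qquad X_i=\mathbf 1_{S_i}(x_i)\,\vphi_r(\cdot-x_i).
\]
Almost surely, $g$ is supported in the closed $r$-neighborhood of $\supp f$. The conditional mean of $X_i$ given $x_1,\dots,x_{i-1}$ is $\overline X_i=\vphi_r*(\mathbf 1_{S_i}f_1)$. The martingale differences $X_i-\overline X_i$ are mutually orthogonal as $\B$-valued random variables. Moreover,
\[
|\wh\vphi(r\eta)|^2\le C(1+r|\eta|)^{-\ga-\ka}\le Cr^{-\ga-\ka}(1+|\eta|)^{-\ga-\ka}.
\]
By the definition of $\ga$, this gives $\|\vphi_r\|_\B^2\le Cr^{-\ga-\ka}\le CR^{\ga+(n+2)\ka}$. Hence
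\[
\EE\Bigl\|\frac1N\sum_i(X_i-\overline X_i)\Bigr\|_\B^2\le\frac1N\|\vphi_r\|_\B^2\le CR^{-\ka}.
\]
Convolution with $\vphi_r$ is a contraction in $\B$. So (\ref{e:f1}) and (\ref{e:h}) imply
\begin{align*}
\|\overline X_i-f\|_\B&\le C\|(1-\mathbf 1_{S_i})f_1\|_{L^2}+\|f_1-f\|_\B+\|\vphi_r*f-f\|_\B\\
&\le C\bigl(R^{3\si/2-\la}+R^{-\si}+r\bigr)\le CR^{-\si}.
\end{align*}
Thus, $\EE\bigl(\|g-f\|_\B^2+R^{-\ga}\|h_*\|_R^2\bigr)\le CR^{-\ka}$. From now on we fix points $x_1,\dots,x_N\in\supp f$ for which
\begin{equation}\label{e:choice}
\|g-f\|_\B\le CR^{-\ka/2},\qquad\|h_*\|_R\le CR^{(\ga-\ka)/2}.
\end{equation}

\emph{Step 4. Proof of (\ref{e:step}).}
Let $\mu\in\B_{\supp g}$ and $\|\mu\|_\B\le1$. Take a smooth function $0\le\chi\le1$ that equals $1$ on $B_2$ and is supported in $B_3$. For $i\in I$, put
\[
\chi_i=\chi\Bigl(\frac{\cdot-x_i}r\Bigr),\qquad\psi_i=\chi_i\prod_{j\in I,\ j<i}(1-\chi_j).
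\]
Then $\sum_{i\in I}\psi_i=1$ near $\supp g$, and the derivatives of $\psi_i$ of order $k\le m$ are bounded by $C(N/r)^k$. We have
\[
\wh\mu(\eta)=\sum_{i\in I}e^{-\ii x_i\cdot\eta}F_i(\eta),\qquad\text{where }F_i(\eta)=\<\mu,\psi_ie^{-\ii(x-x_i)\cdot\eta}\>.
\]
Let $T^i\in\Pol_M$ be the Taylor polynomial of $F_i$ at $0$ of degree $M$.

Let $L\in\{M_1,M\}$ and $r|\eta|\le1$. Consider the difference between $e^{-\ii(x-x_i)\cdot\eta}$ and its Taylor polynomial of degree $L$ in $\eta$. On $\supp\psi_i$, its $x$-derivatives of order $k\le m$ are bounded by $Cr^{-k}(r|\eta|)^{L+1}$. Since $\|\mu\|_{H^{-m}}\le C$ and $(N/r)^m\le R^{M_0}$, it follows that
\begin{equation}\label{e:Taylor}
\Bigl|F_i(\eta)-\sum_{j=0}^LT^i_{[j]}(\eta)\Bigr|\le CR^{M_0}(r|\eta|)^{L+1}.
\end{equation}
We use this estimate twice.

First, let $L=M$ and $\eta\in\supp\nu_R$. Then $r|\eta|\le CR^{-\ka}$, and the right side of (\ref{e:Taylor}) is at most $CR^{-2n}$. So the function $\Sigma=\sum_{i\in I}e_{x_i}T^i$ differs from $\wh\mu$ by at most $CR^{-n}$ on $\supp\nu_R$. By (\ref{e:rho}), $\|\wh\mu\|_R\le CR^{-\ga/2}$. As $\ga\le n$, we get
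\begin{equation}\label{e:Sigma}
\|\Sigma\|_R\le CR^{-\ga/2}.
\end{equation}

Second, let $L=M_1$ and $\eta=\xi$. Then $r|\xi|\le R^{-1/2}$, and the right side of (\ref{e:Taylor}) is again at most $CR^{-2n}$. Using $F_i(0)=T^i(0)$, (\ref{e:ax}), and Lemma \ref{l:select} (ii), we obtain
\[
\wh\mu(\xi)-\wh\mu(0)=\sum_{i\in I}(e_{x_i}T^i\,|\,a_{x_i})+O(R^{-n})=(\Sigma\,|\,h_*)+O(R^{-n}).
\]
By (\ref{e:choice}) and (\ref{e:Sigma}), this is $O(R^{-\ka/2})$ uniformly in $\mu$. For large $|\xi|$, this estimate and (\ref{e:choice}) prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Dir} (ii)]
Take $0\le f_0\in C_0^\infty(G)$ with $\|f_0\|_\B=1$. We construct nonnegative test functions $f_k$ and indices $j_1<j_2<\dots$ such that, for $k\ge1$:
\begin{itemize}
\item[(a)] $\supp f_k\subseteq\supp f_{k-1}$ and $\|f_k-f_{k-1}\|_\B\le2^{-k-1}$;
\item[(b)] the measure of $\supp f_k$ and the diameters of its connected components are at most $1/k$;
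\item[(c)] $|\wh\mu(\xi_{j_k})-\wh\mu(0)|\le2^{-k}\|\mu\|_\B$ for all $\mu\in\B_{\supp f_k}$.
\end{itemize}
Suppose that $f_{k-1}$ is constructed. By (a), it is not zero. Proposition \ref{p:step} with $\ep=2^{-k-2}$ gives an index $j_k$ and a function $g$. Let $b\ge0$ be a smooth $2\pi$-periodic function with mean value $1$ supported in a small neighborhood of $2\pi\ZZ$. Multiply $g$ successively by $b(L_1x^1),\dots,b(L_nx^n)$, where $x^l$ are the coordinates of $x$, and denote the product by $f_k$. If the neighborhood is small enough and the numbers $L_l$ are then chosen large enough one after another, (b) holds and $\|f_k-g\|_\B\le2^{-k-2}$ by Lemma \ref{l:osc}. This gives (a). Property (c) holds since $\supp f_k\subseteq\supp g$.

Put $K=\bigcap_k\supp f_k$. By (b), $K$ is totally disconnected and has measure zero. By (c), it is a $\B$-Dirichlet set along $(\xi_{j_k})$. By (a), $f_k$ converges in $\B$ to some $\mu_*\in\B_K$ with $\|\mu_*\|_\B\ge1/2$. Being a nonnegative distribution, $\mu_*$ is a measure. Its support is infinite by Remark \ref{r:points}.
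\end{proof}

\section{Applications to weak and strong maximal operators}\label{s:App}

\begin{thm}\label{t:Green}
Let $P$ be complete and not hypoelliptic, and let $G\subset\RR^n$ be nonempty, bounded, and open. Then there exist a totally disconnected compact set $K\subset G$ of measure zero and, for $\Om=G\setminus K$, functions $u_l\in\ker\Pw$ and $v_l\in C_0^\infty(G)$, $l\in\NN$, such that:
\begin{itemize}
\item[(i)] $\<\Ga u,v_l\>=0$ for all $l$ and all $u\in H^{m-1}_{\mathrm{loc}}(\Om)\cap\dom\Pw$;
\item[(ii)] $\<\Ga u_k,v_l\>$ equals $1$ for $k=l$ and $0$ for $k\ne l$.
\end{itemize}
\end{thm}
\begin{proof}
\emph{Case 1: $\int\Pt^{-2}<\infty$.}
By (H2), there is a sequence $(\zeta_j)$ satisfying (\ref{e:zeros}). Let $K$ consist of a point $z_0\in G$ and a sequence of distinct points $z_l\in G\setminus\{z_0\}$ converging to it. Take $\chi_l\in C_0^\infty(G)$ equal to $1$ near $z_l$ and to $0$ near $K\setminus\{z_l\}$.

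By Remark \ref{r:points}, the space $\B_{\{z_l\}}$ is finite-dimensional and contains $\delta_{z_l}$. Its subspace
\[
\mathcal N_l=\{\mu\in\B_{\{z_l\}}\ :\ \wh\mu(\zeta_j)\to0\}
\]
does not contain $\delta_{z_l}$, because $\im\zeta_j$ is bounded. So there is a test function $w_l$ that annihilates $\mathcal N_l$ and satisfies $w_l(z_l)=1$. Put $v_l=\chi_lw_l$. For $u$ as in (i), Lemma \ref{l:smooth} gives $\chi_l\Ga u\in\mathcal N_l$, which proves (i). By Proposition \ref{p:trace}, there are $u_l\in\ker\Pw$ with $\Ga u_l=\delta_{z_l}$. They satisfy (ii).

\emph{Case 2: $\int\Pt^{-2}=\infty$.}
By Theorem \ref{t:Dir} (i), there are zeros $\zeta_j=\xi_j+\omega_j$ of $P$ with $\xi_j\in U$, $|\xi_j|\to\infty$, and bounded $\omega_j\in\CC^n$. Let $K$ and the measure $\mu_*\in\B_K$ be given by Theorem \ref{t:Dir} (ii). Passing to a subsequence, we may assume that $K$ is a $\B$-Dirichlet set along $(\xi_j)$ and that $\omega_j\to\omega$.

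Let $\mu\in\B_K$. By (\ref{e:mult}), the distributions $e^{-\ii\omega_j\cdot x}\mu$ are bounded in $\B_K$. Their Fourier transforms take the values $\wh\mu(\zeta_j)$ at $\xi_j$ and $\wh\mu(\omega_j)$ at $0$. So Definition \ref{d:Dir} implies that
\begin{equation}\label{e:limit}
\wh\mu(\zeta_j)\to\wh\mu(\omega)\qquad\text{for every }\mu\in\B_K .
\end{equation}

Since $K$ is compact and totally disconnected and $\supp\mu_*$ is infinite, there are pairwise disjoint sets $K_l$, $l\in\NN$, that are open and closed in $K$ and satisfy $\mu_*(K_l)>0$. Take $\chi_l\in C_0^\infty(G)$ equal to $1$ near $K_l$ and to $0$ near $K\setminus K_l$. Put $v_l=\chi_le^{-\ii\omega\cdot x}$. For $u$ as in (i), (\ref{e:limit}) and Lemma \ref{l:smooth} give
\[
\<\Ga u,v_l\>=\wh{\chi_l\Ga u}(\omega)=\lim_{j\to\infty}\wh{\chi_l\Ga u}(\zeta_j)=0 .
\]
By Proposition \ref{p:trace}, there are $u_l\in\ker\Pw$ with $\Ga u_l=\mu_*(K_l)^{-1}e^{\ii\omega\cdot x}\chi_l\mu_*$. They satisfy (ii).
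\end{proof}

The functionals $u\mapsto\<\Ga u,v_l\>$ are continuous on $\dom\Pw$ by (\ref{e:Green}). By (i), they vanish on $\dom\Ps$. By (ii), the functions $u_l$ are then linearly independent modulo $\dom\Ps$. This proves Theorem \ref{t:K}.

\begin{proof}[Proof of Theorem \ref{t:main}]
We use the coordinates $x=(x',x'')$ of Definition \ref{d:complete}. The implication (i) $\Rightarrow$ (ii) is trivial.

(ii) $\Rightarrow$ (iii). Suppose that $P_\circ$ is not hypoelliptic. Then $n'\ge2$ by (H2). Apply Theorem \ref{t:K} to $P_\circ$ and an open ball $G\subset\RR^{n'}$. The set $\Om'=G\setminus K$ is connected, because a set of topological dimension at most $n'-2$ does not separate a connected $n'$-dimensional manifold \cite[Chapter IV]{HW41}. Put $\Om=\Om'\times(0,1)^{n-n'}$. If $n'=n$, we have already contradicted (ii). Otherwise, take $\vphi\in C_0^\infty((0,1)^{n-n'})$ with $\int\vphi=1$ and put
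\[
(Ju)(x')=\int u(x',x'')\,\vphi(x'')\,dx''.
\]
The operator $J$ is bounded from the domain of the weak maximal operator of $P$ in $\Om$ to that of $P_\circ$ in $\Om'$. It is surjective, as one sees from functions independent of $x''$, and it preserves smoothness. So the density of smooth functions for $\Om$ would imply their density for $\Om'$. This contradicts the choice of $K$.

For completeness, we recall the proofs of the remaining implications, which are known from \cite{H55}.

(iii) $\Rightarrow$ (iv). Let $O'\Subset O$ be open balls in $\RR^{n'}$, and let $v$ and $P_\circ(D)v$ belong to $L^2(O)$. Extend $P_\circ(D)v$ by zero to a function $f$, and let $E$ be the fundamental solution of $P_\circ(D)$ from (H1). Then $v-E*f$ is smooth in $O$, and $P_\circ^{(\alpha)}(D)(E*f)=E*P_\circ^{(\alpha)}(D)f\in L^2_{\mathrm{loc}}$. By the closed graph theorem,
\[
\|P_\circ^{(\alpha)}(D)v\|_{L^2(O')}^2\le C\bigl(\|v\|_{L^2(O)}^2+\|P_\circ(D)v\|_{L^2(O)}^2\bigr).
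\]
Apply this for fixed $x''$ to mollifications of $u\in\dom\Pw$, and integrate locally in $x''$. We get $P^{(\alpha)}(D)u\in L^2_{\mathrm{loc}}(\Om)$ for all $\alpha$. The Leibniz formula now gives (iv).

(iv) $\Rightarrow$ (i). Let $u\in\dom\Pw$ and $\ep>0$. Take a partition of unity $(\vphi_k)_{k\ge1}\subset C_0^\infty(\Om)$ subordinate to a locally finite cover of $\Om$ by relatively compact open sets $O_k$. Each $\vphi_ku$ belongs to $\dom\Pw$. By mollification, it can be approximated in the graph norm within $2^{-k}\ep$ by a function from $C_0^\infty(O_k)$. The sum of these functions is smooth in $\Om$ and differs from $u$ by at most $\ep$ in the graph norm.
\end{proof}

\section{Discussion: Green's formula, other domains, and other norms}\label{s:discussion}

Theorem \ref{t:Green} can be read as a statement about boundary conditions. By (\ref{e:Green}), the identity
\[
\int_\Om(P(D)u)\,v_l\,dx=\int_\Om u\,P(-D)v_l\,dx
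\]
holds for all smooth $u\in\dom\Pw$. So, when tested against smooth functions, $v_l$ behaves as if it had zero Cauchy data on $\pa\Om$. Nevertheless, the identity fails for $u=u_l$, and so $v_l$ does not belong to the domain of the minimal operator of $P(-D)$ in $\Om$. Thus, for an operator that is not of local type, boundary conditions on a general domain cannot be identified by integration by parts against smooth functions alone.

Theorem \ref{t:main} classifies operators, not pairs $(P,\Om)$. The domains constructed above are not the interiors of their closures. We do not know for which $P$ the equality $\Ps=\Pw$ holds on all open sets that are the interiors of their closures.

The general question of \cite{GGP17} also concerns $L^p$-norms and families of operators. Our result answers it for one scalar operator with constant coefficients and $p=2$. The proof uses Plancherel's theorem and the description of the trace space by a single weight $\Pt$, and it does not cover systems or $p\ne2$.

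\begin{thebibliography}{99}
\small

\bibitem{A70} M.F. Atiyah, Resolution of singularities and division of distributions, Comm. Pure Appl. Math. 23 (1970), 145--150.

\bibitem{BT87} J. Bourgain, L. Tzafriri, Invertibility of `large' submatrices with applications to the geometry of Banach spaces and harmonic analysis, Israel J. Math. 57 (1987), 137--224.

\bibitem{CM82} D. Cioranescu, F. Murat, Un terme étrange venu d'ailleurs, in: Nonlinear Partial Differential Equations and Their Applications, Collège de France Seminar, Vol. II, Pitman, 1982, 98--138.

\bibitem{F44} K.O. Friedrichs, The identity of weak and strong extensions of differential operators, Trans. Amer. Math. Soc. 55 (1944), 132--151.

\bibitem{GGP17} D. Guidetti, B. Güneysu, D. Pallara, $L^1$-elliptic regularity and $H=W$ on the whole $L^p$-scale on arbitrary manifolds, Ann. Acad. Sci. Fenn. Math. 42 (2017), 497--521; arXiv:1405.2654.

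\bibitem{HP70} R. Harvey, J. Polking, Removable singularities of solutions of linear partial differential equations, Acta Math. 125 (1970), 39--56.

\bibitem{Hi64} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, I, II, Ann. of Math. 79 (1964), 109--326.

\bibitem{H55} L. Hörmander, On the theory of general partial differential operators, Acta Math. 94 (1955), 161--248.

\bibitem{H58} L. Hörmander, Definitions of maximal differential operators, Ark. Mat. 3 (1958), 501--504.

\bibitem{H61} L. Hörmander, Weak and strong extensions of differential operators, Comm. Pure Appl. Math. 14 (1961), 371--379.

\bibitem{H83} L. Hörmander, The Analysis of Linear Partial Differential Operators II, Springer, 1983.

\bibitem{HW41} W. Hurewicz, H. Wallman, Dimension Theory, Princeton University Press, 1941.

\bibitem{LP71} L.-\AA. Lindahl, F. Poulsen (eds.), Thin Sets in Harmonic Analysis, Marcel Dekker, 1971.

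\bibitem{L67} W. Littman, Polar sets and removable singularities of partial differential equations, Ark. Mat. 7 (1967), 1--9.

\bibitem{MS64} N.G. Meyers, J. Serrin, $H=W$, Proc. Nat. Acad. Sci. USA 51 (1964), 1055--1056.

\bibitem{RT75} J. Rauch, M. Taylor, Potential and scattering theory on wildly perturbed domains, J. Funct. Anal. 18 (1975), 27--59.

\bibitem{W09} S. Watanabe, Algebraic Geometry and Statistical Learning Theory, Cambridge University Press, 2009.

\end{thebibliography}
\end{document}
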